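\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\newtheorem*{dav}{David's Theorem}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\Z{\mathbb{Z}}
\def\CC{\mathcal{C}}
\def\wC{\widehat{\mathbb{C}}}
\def\wP{\widehat{\Phi}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The holomorphic motion of the Mandelbrot set extends to the parabolic slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For $|\lambda|<1$, the connectedness locus $M_\lambda$ of $Per_1(\lambda)$ is the image of the Mandelbrot set $M$ under a holomorphic motion. We prove that this motion converges uniformly as $\lambda\to1$ non-tangentially, and that its limit is a homeomorphism onto the parabolic Mandelbrot set $M_1$. Along the radius, the result holds for rational maps with two critical points of any degree. Hence every parabolic Multibrot set is homeomorphic to the Multibrot set of the same degree. The proof uses neither parapuzzles nor Yoccoz's local connectivity theorem. As an application, we show that an isotopy of the plane carries $M$ to $M_1$, and that away from the main cardioid the limit map has a logarithmic modulus of continuity.
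\end{abstract}

\section{Introduction}

Let $Per_1(\lambda)$ be the set of conjugacy classes of quadratic rational maps with a fixed point of multiplier $\lambda$, and let $M_\lambda$ be its connectedness locus. For $|\lambda|<1$, a map in $M_\lambda$ has a polynomial-like restriction, so it is hybrid equivalent to a unique polynomial $z^2+c$ with $c$ in the Mandelbrot set $M$ \cite{DH}. The inverse of this straightening is a holomorphic motion
$$\wP_\lambda:M\rightarrow M_\lambda,\qquad \lambda\in\D$$
(see \cite{GK,BB} and \cite[Section 2]{PR}).

At $\lambda=1$ the polynomial-like restriction is lost. Lomonaco introduced parabolic-like maps to take its place. She proved that in degree $2$ they straighten to members of $Per_1(1)$ \cite{L1}, and that the connectedness locus of a proper family of such maps is a ramified covering of $M_1\setminus\{1\}$ \cite{L2}. So $M_1$ is to parabolic families what $M$ is to polynomial-like ones, and one wants to know how the two model sets are related.

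In computer pictures, $M_\lambda$ appears to deform continuously into $M_1$ as $\lambda$ increases to $1$, and Milnor conjectured that $M_1$ is homeomorphic to $M$ \cite{M1}. Petersen and Roesch proved the conjecture by developing a parabolic version of Yoccoz's theory and matching combinatorial invariants \cite{PR}. Their homeomorphism is not obtained from the motion. They list the lack of a theory for extending $\wP_\lambda$ to $\lambda=1$ among the obstacles to the conjecture, and they show that their map is not H\"older near any point of $\partial M$. In particular no uniform quasiconformal estimate is available.

In this paper we prove that \textit{the motion $\wP_\lambda$ converges uniformly on $M$ as $\lambda\to1$ non-tangentially, and its limit is a homeomorphism onto $M_1$} (see Cor.~\ref{quad}). We work with rational maps of any degree $d\geq2$ having two critical points, a family studied by Milnor in \cite{M2}, and we obtain that \textit{the parabolic Multibrot set of degree $d$ is a uniform limit of copies of the Multibrot set, and is homeomorphic to it} (see Thm.~\ref{main}). To our knowledge the convergence is new in every degree, and the homeomorphism is new for $d\geq3$. For $d=2$ we get a short proof of Milnor's conjecture which is independent of \cite{PR}.

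The surgery we use is the parabolic surgery of Ha\"issinsky \cite{H}, which rests on David's extension of the measurable Riemann mapping theorem. Ha\"issinsky assumes that the critical orbit does not accumulate at the fixed point which becomes parabolic. As observed in \cite{PR}, this excludes almost every point of $\partial M$ for the harmonic measure. We show that David's condition holds without this assumption, and locally uniformly in the parameter, outside the closed main hyperbolic component. Along the boundary of that component we use instead Petersen's form of the Pommerenke--Levin--Yoccoz inequality \cite{P}, which is uniform in $\lambda$.

We do not treat tangential approach to $1$, nor the other roots of unity, where the surgery identifies distinct points of the Julia set.

\section{Definitions and statement of the result}

In this section we define the families and the maps $\Phi_\lambda$ for $\lambda<1$, and we look at the example $d=2$. Then we review the results we quote, give an overview of the proof and state the main result.

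\subsection{The families}

Fix $d\geq2$. Let $P_c(z)=z^d+c$, let $K_c$ be its filled Julia set, and let $M^d$ be the set of $c$ for which $K_c$ is connected. It is a continuum with connected complement. For $c\in M^d$, let $\psi_c:\D\to\wC\setminus K_c$ be the conformal map with $\psi_c(\zeta)\sim1/\zeta$ at $0$. It conjugates $\zeta^d$ to $P_c$. Call $\beta_c$ the landing point of the fixed ray $\psi_c((0,1))$. Set
$$\CC=\{\alpha-\alpha^d\,:\,|d\alpha^{d-1}|\leq1\}.$$
This is the closed main hyperbolic component, that is, the set of $c$ for which $P_c$ has a non-repelling fixed point. We call $\mu(c)=d\alpha^{d-1}$ the multiplier of that point.

A rational map of degree $d$ whose only critical points are $0$ and $\infty$, and which fixes $1$ with multiplier $\lambda\neq0$, has the form
$$G_{\lambda,s}(z)=1+\frac{\lambda(z^d-1)}{d+s(z^d-1)},\qquad s\in\C.$$
The involution $1/z$ exchanges the critical points and conjugates $G_{\lambda,s}$ to $G_{\lambda,d-\lambda-s}$. We have
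$$G_{1,s}(1+x)=1+x+(s_*-s)x^2+O(x^3),\qquad s_*=\frac{d-1}{2}.$$
So $G_{1,s}$ has one attracting petal at $1$ if $s\neq s_*$, and two if $s=s_*$. A finite fixed point $\alpha\neq1$ of $G_{\lambda,s}$ and its multiplier satisfy
\begin{equation}\label{fix}
s=\frac{\lambda}{\alpha-1}-\frac{d}{\alpha^d-1},\qquad G_{\lambda,s}'(\alpha)=\frac{m(\alpha)}{\lambda},
\end{equation}
where
$$m(\alpha)=\frac{d^2\alpha^{d-1}}{(1+\alpha+\dots+\alpha^{d-1})^2}.$$

\begin{defi}
For $0<\lambda<1$, let $M^d_\lambda$ be the set of $s$ such that the critical point $0$ of $G_{\lambda,s}$ is not in the basin of $1$. The \textit{parabolic Multibrot set} $M^d_1$ is defined in the same way with $\lambda=1$, adding the point $s_*$.
\end{defi}

These sets are closed. Up to exchanging the critical points, $M^d_\lambda$ is the connectedness locus of the family $G_{\lambda,s}$ (see \cite{M2}).

\subsection{The maps $\Phi_\lambda$ for $\lambda<1$}\label{attr}

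For $0<\lambda\leq1$, let $B_\lambda$ be the Blaschke product
$$B_\lambda(\zeta)=\frac{\zeta^d+a}{1+a\zeta^d},\qquad 0<a\leq\frac{d-1}{d+1},$$
which has a fixed point $p_\lambda\in(0,1]$ of multiplier $\lambda$. On the unit circle $|B_\lambda'|\leq d^2$, and $B_\lambda'(1)\to1$ as $\lambda\to1$. For $\lambda<1$, every Blaschke product of degree $d$ with a single critical point in $\D$ and a fixed point of multiplier $\lambda$ is conjugate to $B_\lambda$ in a unique way, as one sees by matching Koenigs coordinates and lifting.

Let $\lambda<1$. The circle homeomorphism $\chi_\lambda$ which fixes $1$ and conjugates $\zeta^d$ to $B_\lambda$ is quasisymmetric. Choose a quasiconformal extension $\xi$ of $\chi_\lambda$ to $\D$ which fixes $0$ and is conformal near $0$. For $c\in M^d$, let $h(z)=z+O(1/z)$ be the quasiconformal homeomorphism such that
$$\bar\partial h=0\ \text{ a.e.\ on }K_c,\qquad \Psi=h\circ\psi_c\circ\xi^{-1}\ \text{ is conformal on }\D.$$
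By the gluing argument of \cite{DH}, the map equal to $h\circ P_c\circ h^{-1}$ on $h(K_c)$ and to $\Psi\circ B_\lambda\circ\Psi^{-1}$ elsewhere is rational, and it does not depend on $\xi$ up to affine conjugacy. Its critical points are $h(0)$ and $\infty$, and $x=\Psi(p_\lambda)$ is a fixed point of multiplier $\lambda$. The affine map sending $h(0)$ to $0$ and $x$ to $1$ conjugates it to some $G_{\lambda,s}$. We set $\Phi_\lambda(c)=s$. Since $G_{\lambda,s}(0)=1-\lambda/(d-s)$,
\begin{equation}\label{formula}
\Phi_\lambda(c)=d-\lambda\,\frac{x-h(0)}{x-h(c)}.
\end{equation}

We may choose $\xi$ to conjugate $\zeta^d$ to $B_\lambda$ near the circle. Then $h$ is a hybrid equivalence, so it preserves repelling cycles, their combinatorial rotation numbers, and the multipliers of non-repelling cycles. The following is the classical theory of \cite{DH}; we recall the argument.

\begin{prop}\label{classical}
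For $0<\lambda<1$, the map $\Phi_\lambda$ is a homeomorphism from $M^d$ onto $M^d_\lambda$. For each $c$, the point $\Phi_\lambda(c)$ depends continuously on $\lambda$.
\end{prop}

\begin{proof}
If $s\in M^d_\lambda$, the basin of $1$ is simply connected and $G_{\lambda,s}$ is conjugate there to $B_\lambda$. Reversing the surgery gives the inverse of $\Phi_\lambda$. Continuity in $\lambda$ holds because $\chi_{\lambda'}\circ\chi_\lambda^{-1}$ has quasiconformal extensions with dilatation tending to $1$ as $\lambda'\to\lambda$.

Let $c_n\to c$ in $M^d$, and let $h_n$ be the corresponding homeomorphisms, with $\xi$ equivariant near the circle. If $c$ is an interior point, the maps $\psi_{c_n}\circ\psi_c^{-1}$ come from a holomorphic motion. So they extend to the sphere with dilatation tending to $1$. Hence $h_n\to h$, and we conclude by \eqref{formula}.

If $c\in\partial M^d$, pass to a subsequence such that $h_n$ converges and $\Phi_\lambda(c_n)\to\Phi_\lambda(c')$ for some $c'$. Composing the limit with the inverse of the surgery at $c'$, we get a quasiconformal conjugacy between $P_c$ and $P_{c'}$ equal to $\psi_{c'}\circ\psi_c^{-1}$ outside $K_c$. The complex multiples of its Beltrami coefficient give a holomorphic disc in $M^d$ through $c$ and $c'$. Since $c\in\partial M^d$, this disc is constant.
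\end{proof}

\subsection{Example}\label{example}

Let $d=2$. By \eqref{fix}, the product of the multipliers of the two other fixed points of $G_{\lambda,s}$ is
$$\sigma_\lambda(s)=4s(2-\lambda-s)/\lambda^2.$$
This is the usual coordinate on $Per_1(\lambda)$. For $\lambda=1$ it is the coordinate $B=1-A^2$ of the map $z+1/z+A$ used in \cite{L2}. The function $\sigma_\lambda$ only identifies $s$ with $2-\lambda-s$, so it maps $M^2_\lambda$ homeomorphically onto $M_\lambda$. For $0<\lambda<1$, the motion of the Introduction is $\wP_\lambda=\sigma_\lambda\circ\Phi_\lambda$, and $\wP_0(c)=4c$.

\subsection{Review and overview}\label{review}

We write $|E|$ for the area of $E$. The next statement collects results of David \cite{D}; see also \cite[Chapter 20]{AIM} and \cite{AGRS}.

\begin{dav}
Let $R,b>0$. Consider the Beltrami coefficients which vanish outside $\{|z|<R\}$ and whose dilatation $K$ satisfies $|\{K>x\}|\leq Re^{-bx}$ for all $x>1$. Each has a unique homeomorphic solution $h\in W^{1,1}_{loc}$ with $h(z)=z+O(1/z)$. There are $C,\gamma>0$, depending only on $R$ and $b$, such that:
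\begin{enumerate}
\item for points and sets in $\{|z|<R\}$,
$$|h(z)-h(z')|\leq C\log^{-\gamma}\Big(2+\frac1{|z-z'|}\Big),\qquad |h(E)|\leq C\log^{-\gamma}\Big(2+\frac1{|E|}\Big);$$
\item the inverses $h^{-1}$ are equicontinuous and belong to $W^{1,2}_{loc}$, and $h$, $h^{-1}$ preserve sets of zero area;
\item if the coefficients converge a.e.\ within this class, the solutions converge uniformly.
\end{enumerate}
\end{dav}

A homeomorphism which solves such an equation is called a \textit{David homeomorphism}.

\subsubsection{The Pommerenke--Levin--Yoccoz inequality}
Let $c\in M^d$ and $\lambda<1$. A repelling point of $P_c$ of period $n$ is the landing point of periodic rays, which have some combinatorial rotation number $p/q$. Let $\Lambda$ be the multiplier of $B_\lambda^{nq}$ at the point of the circle given by one of these rays. By \cite{P}, the multiplier of the corresponding cycle of $G_{\lambda,\Phi_\lambda(c)}$ has a logarithm $L$ with
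\begin{equation}\label{ply}
\Big|L-2\pi i\frac pq\Big|\leq\frac{2\log\Lambda}{q^2}\leq\frac{4n\log d}{q}.
\end{equation}

\subsubsection{Limbs}\label{limbs}
We use the following facts (see \cite{Hu,M3,S}). Let $W$ be a hyperbolic component of $M^d$ of period $n$. At each of the finitely many points of $\partial W$ with multiplier $e^{2\pi ip/q}$, $q\geq2$, there is attached a \textit{limb}. It is compact and meets $\overline W$ only at that point, its root. At every other parameter of the limb, $P_c$ has a repelling cycle of period $n$ with rotation number $p/q$. The diameters of the limbs of $W$ tend to $0$ as $q\to\infty$. The set $M^d$ is the union of $\CC$ and its limbs. Each limb of $\CC$ is the union of the closure of the satellite component at its root and the limbs of that component.

We also use the Fatou--Shishikura inequality \cite{Sh}, in the form that $G_{\lambda,s}$ has at most two non-repelling cycles, and that $G_{1,s_*}$ has only one.

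\subsubsection{Overview}
In Section \ref{surgery} we estimate the area of the set of orbits which come close to $\beta_c$, and we deduce that the surgery converges for $c\notin\CC$. In Section \ref{properties} we prove that $\Phi_\lambda$ converges uniformly on all of $M^d$, and that the limit is injective. In Section \ref{final} we identify the image and return to $d=2$. This gives the following results.

\begin{teor}\label{main}
For every $d\geq2$, the maps $\Phi_\lambda:M^d\to M^d_\lambda$ converge uniformly, as $\lambda$ increases to $1$, to a homeomorphism $\Phi_1:M^d\to M^d_1$.

For $c\in M^d\setminus\CC$ there is a David homeomorphism of the sphere, with $\bar\partial=0$ a.e.\ on $K_c$, which conjugates $P_c$ on $K_c$ to $G_{1,\Phi_1(c)}$ on the complement of the basin of $1$. On each compact subset of $M^d\setminus\CC$ we have $|\Phi_\lambda-\Phi_1|\leq C(1-\lambda)^\gamma$ for $\lambda$ close to $1$, with some $C,\gamma>0$.
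\end{teor}

\begin{cor}\label{quad}
Let $d=2$ and $\wP_1=\sigma_1\circ\Phi_1:M\to M_1$.
\begin{enumerate}
\item As $\lambda\to1$ non-tangentially in $\D$, the motion $\wP_\lambda$ converges uniformly on $M$ to the homeomorphism $\wP_1$. In particular $M_\lambda\to M_1$ in the Hausdorff metric.
\item The family $(\wP_\lambda)_{0\leq\lambda\leq1}$ extends to an isotopy of the plane.
\item On each compact subset of $M\setminus\CC$ there are $C,\gamma>0$ such that
$$|\wP_1(c)-\wP_1(c')|\leq C\log^{-\gamma}\big(2+1/|c-c'|\big).$$
\end{enumerate}
\end{cor}

\section{Area estimates and parabolic surgery}\label{surgery}

In this section we first prove a lemma on the area of preimages under maps of bounded degree, and we apply it to the puzzle pieces at $\beta_c$. Then we choose extensions of $\chi_\lambda$ whose dilatation is large only on orbits passing near $1$. Finally we combine the two constructions.

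\subsection{Thick sets}

Let $Y\neq\C$ be a simply connected domain in $\C$. We call an open set $N\subset Y$ \textit{$(R,r)$-thick} if every point of $Y$ is within hyperbolic distance $R$ of the center of a hyperbolic disc of radius $r$ contained in $N$. A $K$-quasiconformal map preserves thickness, with constants depending on $K$.

\begin{lem}\label{thick}
There is $\eta=\eta(R,r,d)>0$ with the following property. If $W$ is a bounded simply connected domain, $f:W\to Y$ is proper and holomorphic of degree at most $d$, and $N\subset Y$ is $(R,r)$-thick, then $|f^{-1}(N)|\geq\eta|W|$.
\end{lem}

\begin{proof}
Take $z\in W$ and uniformize $W$, $Y$ with $z$, $f(z)$ at the origin. Then $f$ is a Blaschke product fixing $0$, so the moduli of the preimages of a point $y$ have product $|y|$. One of them is therefore at most $|y|^{1/d}$. Together with the Schwarz Lemma, this shows that $f^{-1}(N)$ is $(R',r)$-thick in $W$, with $R'=R'(R,d)$.

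Choose a maximal set of points of $W$ at mutual distance at least $2(R'+r)$. The discs of radius $R'+r$ about them are disjoint, and each contains a disc of radius $r$ lying in $f^{-1}(N)$. The discs of radius $2(R'+r)$ cover $W$. By the Koebe distortion theorem, the Euclidean area of each small disc is at least a fixed fraction of that of the corresponding large one.
\end{proof}

\subsection{Orbits which come close to $\beta_c$}

Fix a constant $C_0$, to be chosen in \ref{models}. For real $k\geq0$ set
$$\Sigma_k=\{e^{-x+iy}:0<x\leq d^{-k},\ |y|\leq C_0x\},$$
$$E_k=\{\zeta\in\D:\zeta^{d^n}\in\Sigma_k\text{ for some }n\geq0\}.$$

\begin{prop}\label{area}
For every compact set $Q\subset M^d\setminus\CC$ there are $C>0$ and $\rho<1$ such that, for all $c\in Q$ and $k\geq0$,
$$|\psi_c(E_k)|\leq C\rho^k,\qquad \psi_c(\Sigma_k)\subset\{|z-\beta_c|\leq C\rho^k\}.$$
\end{prop}

The proof sums over first entry puzzle pieces, a device familiar from the work of Lyubich and Shishikura on the area of Julia sets. Lemma \ref{thick} lets us do without an annulus around these pieces, and this is why no condition on the critical orbit is needed.

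\begin{proof}
It is enough to consider $c\in M^d$ close to a given $c_0\notin\CC$. Write $P=P_c$ and $\beta=\beta_c$.

\textit{The pieces at $\beta$.} By \ref{limbs}, $P$ has a repelling fixed point $\alpha$ at which a cycle of $q\geq2$ rays lands. The set $\Theta$ of their angles is the same for all $c$ near $c_0$. These rays cut the plane into sectors $S_0,\dots,S_{q-1}$, with $0\in S_0$ and $c\in S_1$. For $j\neq0$, $P$ maps $S_j$ univalently onto $S_{j+1}$, where $S_q=S_0$. Hence $\beta\in S_0$.

Let $Y_0$ be the part of $S_0$ of potential less than $1$, and let $Y_k$ be the component of $P^{-k}(Y_0)$ containing $\beta$. Since $c\notin\overline{S_0}$, the map $P:Y_1\to Y_0$ is conformal. The preimage of $S_0$ with vertex $\alpha$ is $S_{q-1}$, which does not contain $\beta$. So $Y_1$ lies in a sector whose vertex is another preimage of $\alpha$. It follows that $\overline{Y_1}\subset Y_0$, and that the angles of the rays meeting $Y_1$ lie in a closed arc $I$ disjoint from $\Theta$.

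Let $g:Y_0\to Y_1$ be the inverse of $P$. Then $Y_k=g^k(Y_0)$, and the diameters of the $Y_k$ decrease geometrically, uniformly near $c_0$. Near the fixed ray, $g$ divides angles and potentials by $d$. So $\psi_c(\Sigma_{k+k_0})\subset Y_k$ for all integers $k\geq0$, with $k_0$ independent of $c$. This proves the second assertion.

Let $A_k$ be the set of points whose orbit meets $Y_k$. Then $\psi_c(E_{k+k_0})\subset A_k$, and it remains to prove that
\begin{equation}\label{decay}
|A_{k+1}|\leq(1-\eta)|A_k|
\end{equation}
with $\eta>0$ independent of $k$ and $c$.

\textit{A thick set which never returns.} Fix $\epsilon>0$ smaller than the distance between $\Theta$ and $I$. Let $V$ be the set of points outside $K_c$ whose potential $x$ exceeds $1/d$, or whose angle is at distance less than $\epsilon x$ from $\Theta$. Then $P(V)\subset V$ and $V\cap Y_1=\emptyset$. So no orbit starting in $N=V\cap Y_0$ meets $Y_1$.

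We claim that $N$ is thick in $Y_0$, uniformly in $c$. First let $c=c_0$. The set $Y_0\setminus N$ accumulates on $\partial Y_0$ only at $\alpha$. Near $\alpha$, both $Y_0$ and $N$ are invariant under the inverse branch of $P^q$ fixing $\alpha$, and the quotient of $Y_0\setminus N$ by this branch is compact. By the Koebe theorem, the iterates of this branch change hyperbolic lengths in $Y_0$ near $\alpha$ by a bounded factor. So there are $R,r$ such that each point of $Y_0\setminus N$ is within $R$ of the center of a disc of radius $r$ in $N$. Any other point of $Y_0$ is the center of such a disc, or is within $r$ of $Y_0\setminus N$. This proves the claim for $c_0$.

For $c$ in a neighbourhood of $c_0$ in $\C$, the set $\overline V$ moves holomorphically, keeping B\"ottcher coordinates constant. This is clear for the part of potential at least $\delta$, for any fixed $\delta>0$. If $\delta$ is small, the rest of $V$ is obtained from that part by the inverse branch of $P^q$ at $\alpha$. As $\partial Y_0\subset\overline V$, the $\lambda$-Lemma gives uniformly quasiconformal maps carrying the pair $(Y_0,N)$ for $c_0$ to the pair for $c$. The claim follows.

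\textit{First entry.} Let $z\in A_k$, let $n\geq0$ be the first time with $P^n(z)\in Y_k$, and let $W$ be the component of $P^{-n}(Y_k)$ containing $z$. Two puzzle pieces are nested or disjoint, so every point of $W$ has first entry time $n$. The pieces $W$ obtained in this way partition $A_k$. The pieces $W,P(W),\dots,P^{n-1}(W)$ have different entry times, so at most one contains the critical point. Hence
$$P^{n+k}:W\rightarrow Y_0$$
is proper of degree at most $d$.

Let $w\in W$ with $P^{n+k}(w)\in N$. Before time $n$ its orbit avoids $Y_k$. At time $n+j$, with $0\leq j\leq k$, it lies in $g^{k-j}(N)$, which is disjoint from $Y_{k-j+1}\supset Y_{k+1}$. Afterwards it avoids $Y_1$. So $w\notin A_{k+1}$. By Lemma \ref{thick}, $|W\setminus A_{k+1}|\geq\eta|W|$. Summing over $W$ gives \eqref{decay}.
\end{proof}

\subsection{Extensions of the circle conjugacies}\label{models}

For $t\geq1$ set $\lambda(t)=\exp(-\pi/(t+2))$, so that $t$ is comparable to $1/(1-\lambda(t))$. The next construction is a version with a parameter of the one in \cite{H}.

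\begin{prop}\label{xi}
One can choose $C_0$, $C$ and, for all large $t$, a quasiconformal extension $\xi_t$ of $\chi_{\lambda(t)}$ such that:
\begin{enumerate}
\item $\xi_t(0)=0$, and $\xi_t$ is conformal on a fixed neighbourhood of $0$;
\item for every $k\geq0$, the dilatation of $\xi_t$ is at most $C(k+1)$ outside $E_k$;
\item for $t'\geq t$, the Beltrami coefficients of $\xi_t$ and $\xi_{t'}$ agree outside $E_{t/3}$, and if $t'\leq2t$ then $\xi_{t'}\circ\xi_t^{-1}$ is $C$-quasiconformal;
\item $\xi_t^{-1}(p_{\lambda(t)})\in\Sigma_{t/3}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z_t$ be the cylinder $\C/2i(t+2)\Z$, completed by a point $\omega$ at $\re w=+\infty$. The translation $w\mapsto w+1$ fixes $\omega$ with multiplier $\lambda(t)$. In every $Z_t$ consider the half-strips
$$T=\{\re w\leq0,\ |\im w|\leq2\},\qquad T'=\{\re w\leq-2,\ |\im w|\leq1\}.$$

\textit{Widening the cylinder.} We define a quasiconformal map $\theta_t:Z_1\to Z_t$ which is the identity on $T$ and commutes with complex conjugation. Call $k=-\re w$ the \textit{depth} of a point $w\in Z_1\setminus T$. For $k\geq1$, the points of depth $k$ form a vertical segment $J_k$ from $-k+2i$ to $-k+4i\equiv-k-2i$.

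For $1\leq k\leq t/2$, map $J_k$ with constant speed onto the part outside $T$ of the boundary of the rectangle $\{|\re w|\leq k,\ |\im w|\leq k+2\}$. For $k\geq t$, map $J_k$ with constant speed onto the vertical segment from $-k+2i$ to $-k+(2t+2)i$. Map the part of depth at most $1$, including $\omega$, onto the region between $T$ and $\theta_t(J_1)$ by a quasiconformal map independent of $t$.

There remains the rectangle $t/2\leq k\leq t$, which must be mapped onto the quadrilateral between $\theta_t(J_{t/2})$ and $\theta_t(J_t)$. This quadrilateral contains $\omega$. After rescaling by $1/t$, it converges to a non-degenerate quadrilateral as $t\to\infty$. So we may stretch the rectangle vertically by the factor $t$, and then apply a uniformly quasiconformal map with constant speed on each side. The resulting map has these properties:
\begin{itemize}
\item[(a)] at depth $k\geq1$, its Beltrami coefficient is within bounded hyperbolic distance of that of the vertical stretch by $\min(k,t)$;
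\item[(b)] at depth at most $t/2$, its Beltrami coefficient does not depend on $t$;
\item[(c)] $\theta_t^{-1}(\omega)$ has depth at least $t/2$.
\end{itemize}

\textit{The new Blaschke product.} Let $B=B_{\lambda(1)}$ and $p=p_{\lambda(1)}$. The orbit of the critical point $0$ lies in $[0,p)$. So the inverse of the Koenigs coordinate embeds $Z_1\setminus(-\infty,-7/2]$ conformally in $\D$, conjugating $w+1$ to $B$. Here we normalize so that the tip $-7/2$ corresponds to $0$. The line $\im w=3$ corresponds to the interval $(p,1)$. Let $\Pi\subset\D$ be the image of $Z_1\setminus T'$. It is forward invariant, and it absorbs every orbit in $\D$.

Define $F_t=\theta_t^{-1}\circ(w+1)\circ\theta_t$ on $\Pi$, and $F_t=B$ on $\overline\D\setminus\Pi$. The two definitions agree near $\partial T'$. On $\Pi$ take the Beltrami coefficient of $\theta_t$, and extend it to $\D$ by pulling back under the first landing map of $B$ to $\Pi$. The result is bounded, symmetric and $F_t$-invariant. Let $\eta_t:\D\to\D$ be the solution fixing $0$ and $1$.

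The map $\eta_t\circ F_t\circ\eta_t^{-1}$ is a real Blaschke product of degree $d$ which fixes $1$. Its only critical point in $\D$ is $0$, its critical value is positive, and it has a fixed point of multiplier $\lambda(t)$. So it is $B_{\lambda(t)}$.

Fix an extension $\xi$ of $\chi_{\lambda(1)}$ as in \ref{attr} which is equivariant near the circle, and set $\xi_t=\eta_t\circ\xi$. This extends $\chi_{\lambda(t)}$.

The orbit of $0$ first enters $\Pi$ at $w=-3/2$, near which $\theta_t$ is the identity. This gives (1). For $k$ large, the points of depth at least $k$ are the images of a compact subset of $\D$ under iterates of the inverse branch of $B$ fixing $1$. So for suitable $C_0$ and $k_1$, their preimages under $\xi$ lie in $\Sigma_{k-k_1}$. Hence, if $k$ is large and the $B$-orbit of $\xi(\zeta)$ lands in $\Pi$ at depth at least $k$, then $\zeta\in E_{k-k_1}$. Now (2), (3) and (4) follow from (a), (b) and (c).
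\end{proof}

\subsection{Convergence of the surgery outside $\CC$}

For $c\in M^d$, let $h_{t,c}$ and $\Psi_{t,c}$ be the maps of \ref{attr} built from $\xi_t$, and set $x_{t,c}=\Psi_{t,c}(p_{\lambda(t)})$.

\begin{prop}\label{conv}
Let $Q\subset M^d\setminus\CC$ be compact. For $c\in Q$, the maps $h_{t,c}$ converge as $t\to\infty$ to a David homeomorphism $h_{\infty,c}$ with $\bar\partial h_{\infty,c}=0$ a.e.\ on $K_c$, and $\Phi_\lambda(c)$ converges to
$$\Phi_1(c)=d-\frac{h_{\infty,c}(\beta_c)-h_{\infty,c}(0)}{h_{\infty,c}(\beta_c)-h_{\infty,c}(c)}.$$
In both cases the error is at most $Ct^{-\gamma}$, with $C,\gamma>0$ depending only on $Q$.
\end{prop}

\begin{proof}
We drop the index $c$. By Prop.~\ref{xi}(1), the Beltrami coefficients of the $h_t$ vanish outside a fixed disc. By Prop.~\ref{xi}(2) and Prop.~\ref{area}, their dilatation exceeds $C(k+1)$ only on a set of area at most $C\rho^k$. So David's Theorem applies, with constants independent of $t$ and of $c\in Q$. At each point the coefficients are eventually constant, so $h_t$ converges to a David homeomorphism $h_\infty$.

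Let $t\leq t'\leq2t$. The map $f=h_{t'}\circ h_t^{-1}$ is $C$-quasiconformal and $f(z)=z+O(1/z)$. Its Beltrami coefficient $\nu$ is supported on $h_t(\psi_c(E_{t/3}))$. By David's Theorem this set lies in a fixed disc and has area at most $Ct^{-\gamma}$. For a fixed $p>2$ close to $2$ we have $\|\bar\partial f\|_p\leq C\|\nu\|_p$, and $f-\mathrm{id}$ is the Cauchy transform of $\bar\partial f$. Thus $\|h_{t'}-h_t\|_\infty\leq Ct^{-\gamma/p}$. Summing over dyadic values of $t$ and renaming $\gamma$, we get $\|h_t-h_\infty\|_\infty\leq Ct^{-\gamma}$.

By Prop.~\ref{xi}(4) and Prop.~\ref{area}, $x_t$ is the image under $h_t$ of a point at distance at most $C\rho^{t/3}$ from $\beta_c$. So $|x_t-h_\infty(\beta_c)|\leq Ct^{-\gamma}$, decreasing $\gamma$ if necessary. The point $\beta_c$ is different from $0$ and from $c$, and the inverses of the $h_t$ are equicontinuous. So the numerator and the denominator in \eqref{formula} stay away from $0$, and the estimate for $\Phi_\lambda$ follows.
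\end{proof}

Let $h_c$ be the composition of $h_{\infty,c}$ with the affine map for which $h_c(0)=0$ and $h_c(\beta_c)=1$.

\begin{prop}\label{dyn}
Let $c\in M^d\setminus\CC$ and $G=G_{1,\Phi_1(c)}$. Then $h_c$ conjugates $P_c$ on $K_c$ to $G$ on the complement of the basin of $1$. Moreover $\Phi_1(c)\in M^d_1\setminus\{s_*\}$, and every fixed point of $G$ other than $1$ is repelling.
\end{prop}

\begin{proof}
The relation $h_c\circ P_c=G\circ h_c$ on $K_c$ follows by passing to the limit. By the Carath\'eodory kernel theorem, the maps $\Psi_{t,c}$, after the same normalization, converge along a subsequence to a conformal map $\Psi_c:\D\to\wC\setminus h_c(K_c)$. It conjugates $B_1$ to $G$. So $\wC\setminus h_c(K_c)$ lies in the Fatou component of $\infty$.

All fixed points of $P_c$ are repelling. Hence each fixed point of $G$ in $h_c(K_c)$ has a neighbourhood which contains no other orbit of $h_c(K_c)$. In particular $h_c(K_c)$, which contains $0$, is disjoint from the basin of $1$. Every petal at $1$ attracts a critical point, which must then be $\infty$. So there is only one petal, and the basin of $1$ is $\wC\setminus h_c(K_c)$.

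Finally, every neighbourhood of a non-repelling fixed point contains other orbits (see \cite{PM} for the irrational case). If the fixed point is not $1$, these orbits avoid the basin of $1$ and so lie in $h_c(K_c)$. This is impossible.
\end{proof}

\section{Properties of the map $\Phi_1$}\label{properties}

In this section we first prove that $\Phi_\lambda$ converges uniformly on the whole of $M^d$, so that $\Phi_1$ is defined and continuous there (see Prop.~\ref{unif}). Then we describe $\Phi_1$ on $\CC$ (see Prop.~\ref{card}), and we prove that it is injective (see Prop.~\ref{inj}).

\subsection{Uniform convergence}

\begin{lem}\label{bounded}
The set of all $\Phi_\lambda(c)$ with $c\in M^d$ and $1/2\leq\lambda<1$ is bounded.
\end{lem}

\begin{proof}
By \eqref{ply}, the multipliers of the fixed points of these maps have modulus at most $d^4$. By \eqref{fix}, for large $s$ the map $G_{\lambda,s}$ has a fixed point close to $e^{2\pi i/d}$, which is a pole of $m$. Its multiplier tends to $\infty$ with $s$.
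\end{proof}

\begin{lem}\label{two}
Let $\lambda_k<1$ tend to $1$, let $s_k\to s\neq s_*$, and let $n\geq1$. There is a disc about $1$ in which, for large $k$, the map $G_{\lambda_k,s_k}^n$ has exactly one fixed point other than $1$. It is a repelling fixed point of $G_{\lambda_k,s_k}$.
\end{lem}

\begin{proof}
The point $1$ is a double fixed point of both $G_{1,s}$ and $G_{1,s}^n$. So there is exactly one other fixed point nearby; it is simple, and fixed by $G_{\lambda_k,s_k}$. If $\mu_k$ is its multiplier, the sum of the indices $1/(1-\lambda_k)+1/(1-\mu_k)$ has a finite limit. Thus $\re 1/(1-\mu_k)\to-\infty$, which forces $|\mu_k|>1$.
\end{proof}

For $n\geq1$ and $|\mu|=1$, let $X(n,\mu)$ be the set of $s$ such that $G_{1,s}^n$ has a fixed point other than $1$ with multiplier $\mu$. This set is defined by algebraic conditions, so it is finite or has finite complement. It misses a neighbourhood of $s=d-1$, where the second non-repelling cycle is an attracting fixed point near $0$. So $X(n,\mu)$ is finite.

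\begin{prop}\label{unif}
The maps $\Phi_\lambda$ converge uniformly on $M^d$ as $\lambda\to1$. Their limit $\Phi_1$ is continuous.
\end{prop}

\begin{proof}
Let $c_k\to c_0$ in $M^d$, let $\lambda_k\to1$, and set
$$\Gamma_k=\{\Phi_\lambda(c_k):\lambda_k\leq\lambda<1\}.$$
By compactness of $M^d$, it is enough to prove that the diameter of $\Gamma_k$ tends to $0$ along a subsequence. If all but finitely many $c_k$ lie in a compact subset of $M^d\setminus\CC$, this follows from Prop.~\ref{conv}. So assume $c_0\in\CC$. The sets $\Gamma_k$ are connected and uniformly bounded. Hence it suffices to show that they accumulate on a finite set. If $c_0$ is interior to $\CC$, this is immediate: the limit maps have a fixed point of multiplier $\mu(c_0)\neq1$, and by \eqref{fix} this leaves finitely many values of $s$.

Let $c_0\in\partial\CC$. By \ref{limbs}, after passing to a subsequence one of the following holds.
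\begin{itemize}
\item[(i)] All $c_k$ lie in $\CC$, or they lie in pairwise distinct limbs of $\CC$, away from the roots. Set $n=1$ and $\mu_0=\mu(c_0)$.
\item[(ii)] The point $c_0$ is the root of a satellite component $W$ of period $n>1$. All $c_k$ lie in $\overline W\setminus\{c_0\}$, or they lie in pairwise distinct limbs of $W$, away from the roots. Set $\mu_0=1$.
\end{itemize}
When the $c_k$ lie in limbs with rotation numbers $p_k/q_k$, we have $q_k\to\infty$, and the roots of these limbs tend to $c_0$. So $e^{2\pi ip_k/q_k}\to\mu_0$.

Non-repelling multipliers are preserved by $\Phi_\lambda$, and \eqref{ply} is uniform in $\lambda$. Therefore, for every $\lambda<1$, the map $G_{\lambda,\Phi_\lambda(c_k)}$ has a point $y\neq1$ of exact period $n$ whose multiplier tends to $\mu_0$ as $k\to\infty$, uniformly in $\lambda$. This point is non-repelling, or it is repelling with non-zero rotation number.

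Let $s\neq s_*$ be an accumulation point of the $\Gamma_k$, and pass to a sequence of maps converging to $G_{1,s}$ along which $y$ converges. If the limit of $y$ is not $1$, then $s\in X(n,\mu_0)$.

Suppose that $y\to1$. By Lemma \ref{two}, $y$ is a repelling fixed point, and no third fixed point tends to $1$. Let $y'\neq1$ be the fixed point corresponding to $\beta_{c_k}$. It is parabolic with multiplier $1$, or repelling with rotation number $0$. So $y'\neq y$, and $y'$ stays away from $1$. In the repelling case, the first inequality in \eqref{ply} with $\Lambda=B_\lambda'(1)\to1$ shows that the multiplier of $y'$ tends to $1$. Hence $s\in X(1,1)$ in both cases.

So the $\Gamma_k$ accumulate on the finite set $\{s_*\}\cup X(n,\mu_0)\cup X(1,1)$. Continuity of the limit follows from Prop.~\ref{classical}.
\end{proof}

\subsection{The map $\Phi_1$ on the main component}

\begin{prop}\label{card}
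The map $\Phi_1$ is injective on $\CC$, and $s_*\in\Phi_1(\CC)\subset M^d_1$. For $c\in\CC$, either $\Phi_1(c)=s_*$, or $G_{1,\Phi_1(c)}$ has a non-repelling fixed point other than $1$.
\end{prop}

\begin{proof}
The function $m$ has degree $2d-2$, hence $4d-6$ critical points. Of these, $d-2$ are at $0$, $d-2$ are at $\infty$, and $d-1$ are the double poles on the unit circle. On the circle
$$m(e^{2iy})=\Big(\frac{d\sin y}{\sin dy}\Big)^2\geq1,$$
with equality only at the point $1$. So each of the $d-1$ arcs between consecutive poles contains a critical point, and this accounts for all of them.

Let $\Omega$ be the component of $\{|m|<1\}$ containing $0$. It lies in $\D$ and contains $[0,1)$. Its closure contains no critical point other than $1$ and possibly $0$. Near $1$ it is the inner one of the two sectors where $|m|<1$. Hence there is a homeomorphism $u:\overline\Omega\to\overline\D$ with $u^{d-1}=m$. There is likewise a homeomorphism $v:\CC\to\overline\D$ with $v^{d-1}=\mu$.

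For $c\in\CC$ and $\lambda<1$, let $\alpha_\lambda(c)$ be the non-repelling fixed point of $G_{\lambda,\Phi_\lambda(c)}$ other than $1$. It is continuous in $c$, it vanishes at $c=0$, and $m(\alpha_\lambda(c))=\lambda\mu(c)$ by \eqref{fix}. So $\alpha_\lambda(c)\in\Omega$ and
$$u(\alpha_\lambda(c))=\epsilon\,\lambda^{1/(d-1)}v(c),$$
where $\epsilon^{d-1}=1$ and $\epsilon$ does not depend on $c$. Let $\lambda\to1$ along a sequence on which $\epsilon$ is constant. Then $\alpha_\lambda(c)$ tends to $\alpha_1(c)=u^{-1}(\epsilon v(c))$, and $\alpha_1:\CC\to\overline\Omega$ is a bijection.

If $\alpha_1(c)=1$, then $\Phi_1(c)=s_*$ by Lemma \ref{two}. Otherwise $\alpha_1(c)$ is a second non-repelling fixed point of $G_{1,\Phi_1(c)}$. By the Fatou--Shishikura inequality it is the only one, and $\Phi_1(c)\neq s_*$. So $\Phi_1(c)$ determines $\alpha_1(c)$, and hence $c$. Since $1\in\overline\Omega$, the value $s_*$ is attained.

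If $c$ is interior to $\CC$, the fixed point $\alpha_1(c)$ attracts a critical point. This cannot be $\infty$, because the same would then hold for $G_{\lambda,\Phi_\lambda(c)}$ with $\lambda$ near $1$. So it is $0$, and $\Phi_1(c)\in M^d_1$. As $M^d_1$ is closed, $\Phi_1(\CC)\subset M^d_1$.
\end{proof}

\subsection{Injectivity}

The regularity argument below is of the kind used for removability questions in \cite{LMMN}.

\begin{prop}\label{inj}
The map $\Phi_1$ is injective on $M^d$.
\end{prop}

\begin{proof}
By Props.~\ref{dyn} and \ref{card}, it remains to consider $c,c'\notin\CC$ with $\Phi_1(c)=\Phi_1(c')=s$. The maps $\Psi_c$ and $\Psi_{c'}$ in the proof of Prop.~\ref{dyn} both uniformize the basin of $1$ for $G_{1,s}$. They send $0$ to $\infty$ and $B_1(0)$ to $G_{1,s}(\infty)$, so they are equal.

The maps $\xi_t$ fix $0$ and are uniformly quasiconformal on each compact subset of $\D$. So along a subsequence they converge locally uniformly to a map $\xi_\infty:\D\to\D$. Passing to the limit in $h_{t,c}\circ\psi_c=\Psi_{t,c}\circ\xi_t$, and likewise for $c'$, we get
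$$h_c\circ\psi_c=\Psi_c\circ\xi_\infty=h_{c'}\circ\psi_{c'}.$$
Thus the homeomorphism $f=h_{c'}^{-1}\circ h_c$ equals $\psi_{c'}\circ\psi_c^{-1}$ outside $K_c$, and it maps $K_c$ onto $K_{c'}$.

We claim that $f\in W^{1,1}_{loc}$, with derivative given by the chain rule. Let $K$ and $J$ be the dilatation and the Jacobian of $h_c$, so that $|Dh_c|^2=KJ$. For a bounded open set $U$ and $\phi\in W^{1,2}_{loc}$, the Cauchy--Schwarz inequality gives
$$\int_U|D\phi(h_c)|\,|Dh_c|\leq\Big(\int_{h_c(U)}|D\phi|^2\Big)^{1/2}\Big(\int_UK\Big)^{1/2},$$
and $K$ is locally integrable. Approximate $h_{c'}^{-1}$ by smooth maps, locally uniformly and in $W^{1,2}_{loc}$. Applying the inequality to the differences proves the claim.

The maps $h_c$, $h_{c'}$ and their inverses preserve null sets, and $\bar\partial h_c$, $\bar\partial h_{c'}$ vanish a.e.\ on the filled Julia sets. So $\bar\partial f=0$ a.e.\ on $K_c$, hence a.e.\ on $\C$. By Weyl's Lemma $f$ is affine. Since $f(z)=z+O(1/z)$, it is the identity. So $\psi_c=\psi_{c'}$ and $c=c'$.
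\end{proof}

\section{The map $\Phi_1$ is a homeomorphism from $M^d$ to the parabolic Multibrot set $M^d_1$}\label{final}

We now know that $\Phi_1$ is a homeomorphism from $M^d$ onto a compact set $X\subset M^d_1$ containing $s_*$. In this section we prove that $X=M^d_1$, which together with Props.~\ref{conv}, \ref{dyn} and \ref{unif} gives Theorem \ref{main}. Then we deduce Corollary \ref{quad}.

\begin{prop}
$X=M^d_1$.
\end{prop}

\begin{proof}
Set $f_n(s)=G_{1,s}^n(0)$. The map $G_{1,0}$ is a polynomial, so for $s$ near $0$ the critical point $0$ is in the basin of $1$. In particular $f_n\to1$ near $s=0$, and $0\notin X$.

If $f_n(s_1)=0$ for some $n\geq1$, then $s_1\in X$. Indeed $s_1$ is an isolated zero of $f_n$. By Hurwitz's Theorem there are $s(\lambda)\to s_1$ such that $0$ is periodic for $G_{\lambda,s(\lambda)}$. Then $s(\lambda)\in M^d_\lambda=\Phi_\lambda(M^d)$, and $s_1\in X$ by uniform convergence.

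By the usual application of Montel's Theorem, every parameter near which $(f_n)$ is not normal is a limit of such parameters $s_1$. So $(f_n)$ is normal on $\C\setminus X$. This set is connected by Alexander duality, since $X$ is homeomorphic to $M^d$. By Vitali's Theorem, $f_n\to1$ locally uniformly on $\C\setminus X$.

Let $s_0\notin X$; then $s_0\neq s_*$. The orbit of $0$ converges to $1$, so it lies in the basin of $1$ or it hits $1$. Suppose $f_N(s_0)=1$. Choose a point $y_0\neq1$ in a repelling petal, and let $y_j(s)$ be its backward orbit in that petal. These functions are holomorphic near $s_0$ and tend to $1$ uniformly. By Hurwitz's Theorem there are $s_j\to s_0$ with $f_N(s_j)=y_j(s_j)$. Then $f_{N+j}(s_j)=y_0$, which contradicts the locally uniform convergence $f_n\to1$. So $0$ is in the basin of $1$, and $s_0\notin M^d_1$.
\end{proof}

\subsection{The Mandelbrot set is carried to $M_1$ by an isotopy of the plane}

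\begin{proof}[Proof of Corollary \ref{quad}]
By Theorem \ref{main} and \ref{example}, the map $\wP_1$ is a homeomorphism onto $M_1$, and $\wP_\lambda\to\wP_1$ uniformly along the radius.

(1) Let $\lambda_k\to1$ non-tangentially and $c_k\to c$. We must show that $\wP_{\lambda_k}(c_k)\to\wP_1(c)$. Set $\epsilon_k=1-|\lambda_k|$ and
$$u_k(\tau)=\wP_{1-\epsilon_k\tau}(c_k).$$
Every compact subset of $\{\re\tau>0\}$ eventually lies in the domain of $u_k$.

If $c'$ is interior to $\CC$ and $\mu=\mu(c')$, the index formula gives
$$\wP_\lambda(c')=\mu\,\frac{2-\lambda-\mu}{1-\lambda\mu},$$
which tends to $\mu$ as $\lambda\to1$. Choose two such parameters different from $c$. As the motion is injective, $u_k$ omits two holomorphic functions which converge to distinct constants. So $(u_k)$ is normal. It converges to $\wP_1(c)$ on the positive axis, hence locally uniformly on the half-plane. The points $(1-\lambda_k)/\epsilon_k$ stay in a compact subset of the half-plane, and the claim follows.

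(2) The family $(\wP_\lambda\circ\wP_0^{-1})_{0\leq\lambda\leq1}$ is an isotopy of the continuum $4M$ starting at the identity. By the theorem of Oversteegen and Tymchatyn \cite{OT}, every such isotopy of a plane continuum extends to an isotopy of the plane.

(3) For $0<\lambda<1$, the map $\wP_\lambda$ extends to a quasiconformal homeomorphism of $\C$ with dilatation at most $(1+\lambda)/(1-\lambda)$, by S{\l}odkowski's Theorem. The sets $M_\lambda$ are uniformly bounded for $\lambda$ near $1$. Let $c,c'\in M$ with $\delta=|c-c'|$ small. The annulus $\{\delta<|z-c|<1/2\}$ separates $c$ and $c'$ from $\infty$ and from a point of $M$. Teichm\"uller's estimate for the modulus of its image gives
$$|\wP_\lambda(c)-\wP_\lambda(c')|\leq C\delta^{(1-\lambda)/2},$$
with $C$ independent of $\lambda$. If $c,c'$ lie in a given compact subset of $M\setminus\CC$, Theorem \ref{main} then gives
$$|\wP_1(c)-\wP_1(c')|\leq C(1-\lambda)^\gamma+C\delta^{(1-\lambda)/2}.$$
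Taking $1-\lambda=(\log1/\delta)^{-1/2}$ proves the estimate.
\end{proof}

\end{document}
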